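\documentclass[english,a4paper,11pt,twoside]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage{hyperref}
\usepackage[cmtip,all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cat}{\mathscr}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\h}{\mathbf{h}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Bord}{Bord}
\DeclareMathOperator{\Path}{Path}
\DeclareMathOperator{\Diff}{Diff}

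\begin{document}
\title{Group completion for odd-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the stable homology of the moduli space of a compact manifold of dimension $2n+1\geq 7$ under connected sum with $S^n\times S^{n+1}$, with no assumption on the fundamental group or the connectivity. The answer is a fibration over the Madsen--Tillmann infinite loop space. Its fiber is obtained from a groupoid of possibly singular quadratic forms over the group ring by inverting the hyperbolic plane.

As applications we show that the stable homology does not see handles of index at least $n+2$, and we compute it rationally for simply connected manifolds.
\end{abstract}
\tableofcontents
\newpage

\section{Introduction}
By the theorems of Madsen--Weiss \cite{MW} and Galatius--Randal-Williams \cite{GRW14,GRW17}, the moduli space of any compact connected $2m$-manifold with boundary, with a suitable tangential structure $\theta$, acquires the homology of a component of $\Omega^\infty MT\theta$ after connected sum with infinitely many copies of $S^m\times S^m$. In odd dimensions this is false, because the tautological classes of the Hirzebruch polynomials vanish on all bundles of closed odd-dimensional manifolds \cite{Ebert}. The aim of this paper is to find and prove the correct statement.

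Let $n\geq 3$ and $m=n+1$. Fix a map $\theta\colon B\to BO(2m)$ from a connected complex with finite $m$-skeleton, and let $\theta'\colon B'\to BO(2n+1)$ be its pullback. For a non-empty closed $2n$-dimensional $\theta$-manifold $P$ we write $\M(P)$ for the moduli space of compact $\theta$-manifolds $W$ with boundary $P$ whose structure map $W\to B$ is $n$-connected. Every connected manifold with boundary occurs in this way, and the finiteness of $B$ can be dispensed with (see \ref{rem:general}). Let $L\M(P)$ be the result of inverting connected sum with $U=S^n\times S^{n+1}$. The homology of the component of $W$ is the limit over $g$ of the homology of the moduli spaces of $W\#gU$.

The correction term turns out to be a space of a kind studied by Moi. In \cite{Moi} he proves a group completion theorem for the fixed points of a monoid with anti-involution, and for forms in an additive category with duality. Only the hyperbolic forms are inverted, and he observes that the result need not be group complete. We apply this localization to quadratic forms over $\Z[\pi_1W]$ whose underlying module is equipped with a surjection onto the surgery kernel $\pi_{n+1}(B,W)$. This gives an algebraically defined space $GW(W)$. Each of its components has the homology of a stable unitary group $\colim_g\Aut(x\perp\h^g)$, where $\h$ is the hyperbolic plane and the form $x$ may be singular. An algebraic version of surgery makes these spaces into a local system on the cobordism category of dimension $2n+2$, whose classifying space is $\Omega^{\infty-1}MT\theta$. We call the total space $E(P)$. Our main result is the following (see \ref{thm:main}).

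\begin{theorem*}
If $\M(P)$ is non-empty, there is a homotopy cartesian square
\[\xymatrix{L\M(P)\ar[r]\ar[d]&\Omega^\infty MT\theta'\ar[d]\\ E(P)\ar[r]&\Omega^{\infty-1}MT\theta}\]
whose top map is the Pontryagin--Thom map. In particular, for each $W\in\M(P)$ there is a homotopy fiber sequence
\[GW(W)\longrightarrow L\M(P)\longrightarrow\Omega^\infty MT\theta'.\]
\end{theorem*}

When $W\to B$ is $(n+1)$-connected, the relevant component of $GW(W)$ is a component of a classical Grothendieck--Witt space of $\Z[\pi_1W]$ (\ref{ex:classical}). We deduce from the theorem that handles of index at least $n+2$ do not change $L\M(P)$ (\ref{prop:handles}), an odd-dimensional counterpart of the main theorem of \cite{GRW17}. For simply connected manifolds we show, under a non-vanishing hypothesis on $B$, that the stable rational cohomology is generated by tautological classes, and that above degree one the relations of \cite{Ebert} are the only ones (\ref{prop:rational}).

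The closest earlier work concerns $(n-1)$-connected manifolds. Hebestreit and Perlmutter \cite{HP} showed that the group completion of the monoid of all $n$-parallelizable such manifolds is an infinite loop space, for $n\geq4$, $n\neq7$. They asked for its homotopy type, and whether it has cohomology classes not coming from $MT\theta'$. Rationally it has none (\ref{ex:HP}). The suggestion that Grothendieck--Witt theory should enter is also theirs, and the algebraic side has been developed by Hebestreit and Steimle \cite{HS}. Ebert and Reinhold \cite{ER} computed the stable rational cohomology for $gU$ in degrees up to $n-3$, and Perlmutter \cite{Perl} proved homological stability for these manifolds. We say nothing new about stability ranges. When part of the boundary is allowed to move there is no correction term, by Botvinnik--Perlmutter \cite{BP} and Lobo Fernandes \cite{LF}. The forms we use are a variant of the obstructions in Kreck's modified surgery \cite{Kreck}.

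The proof compares $L\M(P)$ with $E(P)$. We show that the fibers of the comparison map are unchanged when handles are attached to $P$, and then identify them by taking a colimit over $P$. The main results imported from elsewhere are the even-dimensional theorem of \cite{GRW17} and the surgery theorems below the middle dimension of \cite{GRW14}.

\section{Localization and resolutions}
This section contains the homotopy theory we need. None of it is new in substance. Categories are $\infty$-categories, $|\cat C|$ is the classifying space of $\cat C$, and colimits and fibers are taken in the homotopical sense.

Let $M$ be an $E_2$-algebra in spaces such that $\pi_0M\cong\mathbb N$, with generator $t$. For an $M$-space $Y$ we put
\[LY=\fib\big(B(Y,M,\ast)\to BM\big)\simeq B(Y,M,\Omega BM).\]
The functor $L$ is left adjoint to the inclusion of those $M$-spaces on which $t$ acts invertibly, and it preserves colimits. The argument of \cite{MS} and \cite[\S3]{Moi} gives $\pi_0LY=\pi_0(Y)[t^{-1}]$ and $H_*(LY)=H_*(Y)[t^{-1}]$.

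\begin{lemma}\label{lem:stable}
Let $Y'\to Y$ be a map of $M$-spaces such that for each $y\in Y$ the colimit of the fibers over $y,yt,yt^2,\dots$ is contractible. Then $LY'\to LY$ is an equivalence. The same holds for the map of classifying spaces induced by an equivariant left or right fibration of categories whose fibers have this property.
\end{lemma}
\begin{proof}
In both cases the map of telescopes along $t$ is an equivalence. Since $M$ is an $E_2$-algebra, $t$ acts by $M$-maps. So each telescope is a colimit of $M$-spaces along maps which $L$ inverts.
\end{proof}

\begin{lemma}[\cite{Puppe}]\label{lem:puppe}
Let $X\to Y$ be a natural transformation of diagrams of spaces whose naturality squares are cartesian. Then $X(i)\simeq Y(i)\times_{\colim Y}\colim X$ for all $i$.
\end{lemma}

Consider a semi-simplicial space in which $X_0$ is Hausdorff, $X_p$ is open in $X_0^{p+1}$ and the face maps are projections. The \emph{link} of a possibly empty simplex $\sigma$ is the semi-simplicial \emph{set} of those $\tau$ for which $(\sigma,\tau)$ is a simplex.

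\begin{lemma}\label{lem:cone}
Suppose that for each finite subcomplex of each link one of the following holds.
\begin{enumerate}[(a)]
\item There is a vertex $w$ of the link such that $(v_0,\dots,v_q,w)$ is in the link for all simplices $(v_0,\dots,v_q)$ of the subcomplex.
\item There are a map $v\mapsto v'$ on vertices and a vertex $w$ of the link such that $(v_0,\dots,v_i,v_i',\dots,v_q')$ and $(v_0',\dots,v_q',w)$ are in the link for all such simplices and all $i$.
\end{enumerate}
Then $|X_\bullet|$ is contractible.
\end{lemma}
\begin{proof}
Either condition gives a null-homotopy of the subcomplex, so the links are contractible. Let $X_{p,q}$ be $X_{p+q+1}$ with the last $q+1$ coordinates made discrete. The map $|X_{p,\bullet}|\to X_p$ is a microfibration with contractible fibers, hence a weak equivalence \cite[\S2]{GRW18}. The resulting equivalence $|X_{\bullet,\bullet}|\to|X_\bullet|$ is homotopic, along straight lines, to a map which factors through the link of the empty simplex.
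\end{proof}

The next lemma isolates an induction of the type used in \cite{GRW17}.

\begin{lemma}\label{lem:induction}
Let $\mathcal T$ be a family of non-empty spaces, each with a rank in $\mathbb N$, such that those of rank $0$ are contractible. Suppose that each $T\in\mathcal T$ of positive rank is the realization of a semi-simplicial space $[p]\mapsto\coprod_{\sigma\in I_p}T_\sigma$ over a contractible semi-simplicial set $I_\bullet$, where $T_\sigma\in\mathcal T$, and $T_\sigma$ has smaller rank than $T$ for $\sigma\in I_0$. Then all members of $\mathcal T$ are contractible.
\end{lemma}
\begin{proof}
Assume that all members are $(c-1)$-connected. If the $T_\sigma$ with $\sigma\in I_0$ are $c$-connected, the map to $I_p$ is $(c+1-p)$-connected in each degree $p$, so $T$ is $c$-connected. By induction on the rank, all members are $c$-connected.
\end{proof}

For $I_\bullet$ we will take either a point in each degree, or the words of distinct letters from an infinite set.

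\section{Quadratic forms over a chain complex}
Let $R$ be a ring with involution and $\varepsilon=\pm1$. For a finitely generated projective module $A$ let $Q(A)$ be Wall's group of $\varepsilon$-quadratic forms, that is, sesquilinear forms on $A$ modulo those of the shape $b-\varepsilon b^*$. We write $\h$ for the hyperbolic plane and $0_k$ for the zero form on $R^k$.

Let $K$ be a connective object of the derived category of $R$ with $H_0K$ finitely generated. Consider the category of pairs $(A,f)$, where $A$ is finitely generated free and $f\colon A\to K$. A pair is \emph{full} if $f$ is onto on $H_0$, and a morphism is a \emph{surjection} if the map of modules is.

\begin{definition}
A \emph{quadratic structure} on $K$ is a presheaf of sets $T$ on this category, with a natural free and transitive action of $Q(A)$ on $T(A,f)$. A \emph{form} over $K$ is a triple $x=(A,f,\tau)$ with $\tau\in T(A,f)$. A morphism of forms is a morphism of pairs which preserves $\tau$. We write $\F(K)$ for the category of forms and surjections, and $\F^+(K)$ for the full subcategory of full forms. Omitting $\tau$ gives categories $\cat S(K)$ and $\cat S^+(K)$.
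\end{definition}

Quadratic structures pull back along maps $K'\to K$. An ordinary form $(A',q)$ can be added to $x$: pull $f$ and $\tau$ back to $A\oplus A'$ and add $q$. We write $\perp$ for this operation. In particular the groupoid of hyperbolic forms over $\Z$ acts, and with $L$ referring to this action we define
\[GW(K)=L|\F^+(K)|.\]

Put $D(x)=H_0\fib(f)$, with its map $\partial\colon D(x)\to A$. The set of homotopy classes of maps $g\colon(A',f')\to(A,f)$ is non-empty if $x$ is full, and it is then a torsor over $\Hom(A',D(x))$. By naturality, $(g+d)^*\tau-g^*\tau$ is pulled back from a quadratic form on $A\oplus D(x)$ which vanishes on $A$. So there are a pairing $\lambda\colon D(x)\times A\to R$ and a quadratic form $\mu$ on $D(x)$, refining $\lambda(-,\partial-)$, such that
\begin{equation}\label{eq:change}
(g+d)^*\tau=g^*\tau+\lambda(d,g)+\mu(d).
\end{equation}
Conversely, such data for one full pair define a quadratic structure by this formula. The \emph{radical} $\Rad(x)$ is the submodule of those $d\in D(x)$ with $\lambda(d,-)=0$ and $\mu(d)=0$.

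The following is a variant of a trick of Quillen \cite{Grayson}.

\begin{lemma}\label{lem:sur}
The space $|\cat S^+(K)|$ is contractible.
\end{lemma}
\begin{proof}
Two objects $A,A'$ both receive surjections from $A\oplus A'$, so the space is connected. Direct sum is associative and commutative, and the fold map $A\oplus A\to A$ is a natural surjection which commutes with the symmetry. Use it to identify base points. Then on each homotopy group direct sum has the form $(u,v)\mapsto\alpha(u)\alpha(v)$, where the two factors commute, and $\alpha(u)\alpha(u)=u$. So $\pi_1$ is abelian and $2\alpha=1$. Associativity gives $\alpha^2=\alpha$ up to the action of $\pi_1$. Hence $\pi_1$ vanishes, and then so do the higher groups.
\end{proof}

A quadratic structure extends uniquely to projective modules. By Lemma \ref{lem:sur} and Quillen's Theorem A, admitting them does not change $|\F^+(K)|$. We will do so whenever we split off a summand.

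\begin{lemma}\label{lem:trunc}
If $K'\to K$ has $1$-connective fiber, then $|\F^+(K')|\simeq|\F^+(K)|$.
\end{lemma}
\begin{proof}
The comma category over $(A,f,\tau)$ is $\cat S^+(A\times_KK')$.
\end{proof}

This leads to a concrete description of $GW(K)$. The structure $T$ descends to the complex obtained from $K$ by killing the homology above degree $1$ and the radical elements of $H_1K\subseteq D(x)$, for $x$ full. By Lemma \ref{lem:trunc} we may assume that this has been done. Define a \emph{reduced form} $\bar x$ to be a full form with zero radical on an arbitrary finitely generated module $\bar A$, where $\tau$ now means a compatible family of elements for all maps from free modules to $\bar A$. By \eqref{eq:change},
\begin{equation}\label{eq:aut}
\Aut(\bar x)=\{d\in\Hom(\bar A,D(\bar x))\mid\lambda(d,\mathrm{id})+\mu(d)=0,\ 1+\partial d\text{ invertible}\}.
\end{equation}

\begin{proposition}\label{prop:reduced}
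The space $|\F^+(K)|$ is equivalent to the groupoid of reduced forms. The component of $\bar x$ in $GW(K)$ has the homology of the discrete group $\colim_g\Aut(\bar x\perp\h^g)$.
\end{proposition}
\begin{proof}
The radical of a full form injects into $A$, and the form descends to a reduced form on the quotient. This functor inverts surjections, and its fiber over $\bar x$ is $\cat S^+(\bar A)$.
\end{proof}

We need two invariance properties of $GW$. A form over $K\oplus R$, with the structure pulled back from $K$, is a pair $(x,u)$ with $u\colon A\to R$.

\begin{lemma}\label{lem:mono}
The functor $x\mapsto(x\perp0_1,\text{last coordinate})$ identifies $GW(K)$ with a union of components of $GW(K\oplus R)$.
\end{lemma}
\begin{proof}
Let $Z(x,u)$ be the space of maps $r\colon R\to\fib(f)$ whose class is radical and satisfies $u(\partial r)=1$. It is covariant for surjections. The objects with $Z\neq\emptyset$ make up a union of components of $\F^+(K\oplus R)$, and adding $\h$ does not affect whether $Z$ is empty. Resolve this union by the \v Cech nerves $Z^{\bullet+1}$. After splitting off $r_0$, the $p$-th term becomes the category of full forms $x$ over $K$ with $p$ radical vectors, namely the $r_i-r_0$. Forgetting these vectors is an equivalence on classifying spaces. Indeed, a homotopy inverse sends $x$ to $x\perp0_p$ with the standard basis, and both composites have natural surjections to the identity. By symmetry all the vertex maps of the resolution are equivalences, so the $0$-th term is equivalent to the realization.
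\end{proof}

Let $z$ be a form on a free module $A_z$. A map $g$ from $z$ to $x$ is \emph{generic} if $D(x)\to A_z^*$, $d\mapsto\lambda(d,g-)$, is onto. It is then split injective on modules. Let $\F^+(K,z)$ be the category of full forms with a generic morphism from $z$, and surjections under $z$.

\begin{proposition}\label{prop:generic}
The map $L|\F^+(K,z)|\to GW(K)$ is an equivalence.
\end{proposition}
\begin{proof}
Write $Y(z)$ for the source. Let $z_0$ be an extension of $z$ to $A_z\oplus R$, and let $z_p$ be its pullback to $A_z\oplus R^{p+1}$ along the sum map, so that $z_p\cong z_0\perp0_p$. We first show that
\begin{equation}\label{eq:res}
|Y(z_\bullet)|\simeq Y(z).
\end{equation}
By Lemma \ref{lem:stable} it suffices to fix a generic $g\colon z\to x$ and to consider its generic extensions $z_p\to x\perp\h^\infty$. These form a union of components in the $(p+1)$-st power of the space of vertices, and we verify condition (b) of Lemma \ref{lem:cone}. Put $v'=v+e$, where $e,e^*$ is the basis of a hyperbolic plane not used so far, a different one for each $v$. This does not change any pulled back form. The vectors $e^*$ show that the required tuples are generic, and also that $g$, $\sigma$ and all the $v'$ are jointly generic. Since $x$ is full, $g$ has an extension $w$ to $A_z\oplus R$ as a map over $K$. By joint genericity and \eqref{eq:change} we can add an element of $D$ to $w$ so that its cross terms with $g$, $\sigma$ and the $v'$ take the required values. Adding $e+e^*r$ from one more plane, for suitable $r\in R$, corrects the diagonal term and makes the result generic. This proves \eqref{eq:res}.

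Next we show that $Y(z\perp0_k)\to Y(z)$ is an equivalence. For $k\geq1$ apply \eqref{eq:res} to the extension $z\perp0_{k-1}\perp\h$ of $z\perp0_k$. The $p$-th term is $Y(z\perp0_{k-1+p}\perp\h)$. Splitting off the image of $\h$ identifies it with $Y(z\perp0_{k-1+p})$, over the self-equivalence $\perp\h$ of $Y(z)$. So Lemma \ref{lem:induction} applies to the fibers over $Y(z)$, with rank $k$.

It follows that for any $z_0$ the face maps in \eqref{eq:res} are equivalences. Thus $Y(z_0)\simeq Y(z)$, and we finish by induction on the rank of $z$.
\end{proof}

Finally, let $\cat Q$ be the category of finitely generated free modules in which a morphism $V\to V'$ is a surjection $p$ together with $q\in Q(V)$, and $(p',q')(p,q)=(p'p,q+p^*q')$. The next proof is a standard vanishing argument in functor homology, going back to Betley, Suslin and Scorichenko (see \cite{DV}).

\begin{lemma}\label{lem:Q}
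The space $|\cat Q|$ is contractible.
\end{lemma}
\begin{proof}
It is a connected H-space, so we need only compute homology. The category $\cat Q$ is fibered over $\cat S=\cat S(0)$, which has a terminal object, and the fibers are the groups $Q(V)$. For $j>0$ the functor $F(V)=H_j(BQ(V))$ is polynomial and $F(0)=0$. It suffices to show that $H_*(\cat S^{op};F)=0$. Together with the endofunctor $-\otimes\Z^r$ of $\cat S$, a homomorphism $a\colon\Z^r\to\Z$ induces an endomorphism of this homology. It is zero if $a=0$. It is the identity if $a$ is onto, because $a$ is then a natural transformation in $\cat S$. For $S\subseteq\{1,\dots,r\}$ let $a_S$ be the sum of the coordinates in $S$. If $r$ exceeds the degree of $F$, then $\sum_S(-1)^{|S|}F(a_S)=0$. Hence the homology is annihilated by $\sum_{S\neq\emptyset}(-1)^{|S|}=-1$.
\end{proof}

\section{Surgery kernels}
From now on $R=\Z[\pi_1B]$, with the involution twisted by $w_1(\theta)$, and $\varepsilon=(-1)^m$. Homology of $\theta$-manifolds has coefficients in $R$. A $\theta$-structure on a $d$-manifold $X$ is one on $TX\oplus\R^{2m-d}$. All embeddings, immersions and diffeomorphisms come with a homotopy between the $\theta$-structures. By Smale--Hirsch theory, a sphere with a null-homotopy in $B$ determines a framed immersion in this sense, and likewise for discs. We replace handles by their framed cores, and call them disjoint when the cores are.

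We use the Whitney trick in the form of \cite[Ch.~5]{Wall}. We also use its relative version \cite[Ch.~4]{Wall}: if $m$-discs in a $2m$-manifold $N$ reach a connected part $Y$ of $\partial N$, and $\pi_1Y\to\pi_1N$ is onto, then their intersections and self-intersections can be \emph{pushed off} across $Y$. Only one of the two sheets has to move. Lastly, concordant embeddings of codimension at least three are isotopic \cite{Hudson}.

\begin{definition}
The category $\cat R(P)$ has $\M(P)$ as its space of objects. A morphism $N\colon W\to W'$ is a $\theta$-cobordism, trivial on the boundary, such that $(N,W)$ and $(N,W')$ are $n$-connected and $A(N)=H_m(N,W)$ is free. It is \emph{full} if $N\to B$ is $m$-connected. The \emph{kernel} of $W$ is the connective complex $K(W)=C_*(B,W)[-m]$.
\end{definition}

Traces of surgeries on $n$-spheres are morphisms. As $B$ has finite $m$-skeleton, each object is the source of a full morphism. A morphism $N$ gives a pair $A(N)\to K(W)$, and every pair comes from a trace.

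Let $N,N'$ be morphisms with source $W$, and let $j\colon N\to N'$ be a continuous map under $W$ and over $B$. Represent elements of $A(N)=\pi_m(N,W)$ by immersed discs with disjointly embedded boundaries. As $j$ is covered by a bundle map, their images under $j$ have preferred regular homotopy classes relative to the boundary. Subtract Wall's intersection and self-intersection numbers in $N$ from those in $N'$. Two choices of representatives differ by a regular homotopy, during which the numbers change only at crossings of the boundaries, and by the same amount in $N$ and in $N'$. The Euler number terms in Wall's identities cancel as well. We obtain a form $q(j)\in Q(A(N))$, and
\begin{equation}\label{eq:chain}
q(j'j)=q(j)+j^*q(j').
\end{equation}

\begin{lemma}\label{lem:T}
There is a quadratic structure on $K(W)$ with forms $x(N)=(A(N),f,\tau_N)$ such that $j^*\tau_{N'}=\tau_N+q(j)$ for all $j$. It is unique up to unique isomorphism. Every form on a free module is isomorphic to some $x(N)$.
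\end{lemma}
\begin{proof}
Choose a full $N_0$. Wall's invariants give a quadratic form $\mu$ on $D=\pi_{m+1}(B,N_0)=H_{m+1}(B,N_0)$ and a pairing $\lambda\colon D\times A(N_0)\to R$. Define $T$ by \eqref{eq:change}. By obstruction theory, homotopy classes of maps $j\colon N\to N_0$ are the same as homotopy classes of maps of pairs over $K(W)$. Adding $d\in\Hom(A(N),D)$ to $j$ adds spheres to the discs, so it adds $\lambda(d,j)+\mu(d)$ to $q(j)$. Thus $\tau_N=j^*\tau_{N_0}-q(j)$ is independent of $j$. The required formula follows from \eqref{eq:chain}, and it forces this construction. Finally, crossing changes in the attaching link of a trace leave the pair unchanged and alter $\tau_N$ by an arbitrary element of $Q(A(N))$, as in Wall's realization theorem \cite[5.8]{Wall}.
\end{proof}

We write $\F(W)$, $\F^+(W)$ and $GW(W)$ for the constructions applied to $K(W)$. They are functorial in two ways.

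First, a morphism $N\colon W\to W'$ gives maps $K(W)\to K(N)\leftarrow K(W')$, where $K(N)=C_*(B,N)[-m]$. A pair $A\to K(W')$ pulls back to the pair $A\times_{K(N)}K(W)$, whose module is an extension of $A$ by $A(N)$. Since $q(\mathrm{id}_N\cup j)$ is the pullback of $q(j)$, this lifts uniquely to forms in such a way that $x(N')\mapsto x(N\cup N')$, compatibly with the action of $Q(A)$. So $\F$ and $\F^+$ are presheaves on $\cat R(P)$.

Second, fix a base disc in each boundary manifold. Call a cobordism $C\colon P\to P'$ \emph{admissible} if $(C,P)$ is $(n-1)$-connected and $C$ contains a product strip joining the base discs. Gluing on $C$ defines a functor $\cat R(P)\to\cat R(P')$. By the uniqueness in Lemma \ref{lem:T}, the quadratic structure on $K(W)$ is pulled back from $K(W\cup C)$. So there are natural functors $\F(W)\to\F(W\cup C)$. They preserve fullness when $(C,P)$ is $n$-connected. As $T$ takes values in sets, these two functorialities inherit their coherence from that of chain complexes.

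\begin{proposition}\label{prop:surgery}
Every morphism $N\colon W\to W'$ induces an equivalence $GW(W')\to GW(W)$.
\end{proposition}
\begin{proof}
Up to an $h$-cobordism, which changes nothing, $N$ is a trace. Let $z=x(N)$. Compare forms over $K(W')$ with forms over $K(W)$ which contain $z$ as a split submodule. Both lie over pairs $A\to K(N)$. On either side the fiber is a set with a free action of $Q(A)$ whose quotient is a torsor over $\Hom(A,A_z^*)$. On the first side this group changes the lift to $K(W')$, since $K(W')\to K(N)$ has fiber $H_m(N,W')=A_z^*$. On the second side it changes the cross term with $z$. Changing the lift means adding belt spheres of $N$ to the attaching spheres in $W'$. In $W$ these are meridians of the attaching link of $N$, so the cross term changes by the same coefficients, up to sign. The two notions therefore agree.

A pair over $K(W')$ is full if and only if the corresponding form $x$ over $K(W)$ is full and the intersection pairing $D(x)\to H_m(N,W')=A_z^*$ is onto. So $\F^+(W')\simeq\F^+(K(W),z)$, and Proposition \ref{prop:generic} applies.
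\end{proof}

\begin{lemma}\label{lem:sieve}
Let $Z$ be a presheaf on $\cat R(P)$, and let $Z^+\subseteq Z$ be a subpresheaf, given by unions of components, such that full morphisms carry $Z$ into $Z^+$. Then $\colim Z^+\simeq\colim Z$.
\end{lemma}
\begin{proof}
Colimits are stable under pullback, so we may assume that $Z$ is represented by an object $W$. We must show that a sieve on $W$ which contains the full morphisms is contractible.

Suppose first that $H_0K(W)$ is generated by spheres in a collar of $P$. Let $N_0$ be the trace of surgeries on them inside the collar. Gluing $N_0$ to the side of a morphism $N$ gives a full morphism which factors naturally through $N$, and also through the fixed morphism $(W\times[0,1])\cup N_0$. This contracts the sieve.

In general, choose disjoint $n$-spheres generating $H_0K(W)$, and tube them to $P$ to obtain a family of neat $n$-discs. Let $I$ be the discrete set of its parallel copies. For a word $\sigma$ of distinct letters from $I$ let $W_\sigma$ be the complement of those copies. The module $H_0K(W_\sigma)$ is generated by longitudes and meridians in the boundary. So the preimage of our sieve is a contractible sieve on $W_\sigma$. It remains to see that the nerves of these sieves resolve the nerve of the given one, and we check this in each degree.

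Fix a chain of morphisms $N_r,\dots,N_1$ ending at $W$. A simplex of the fiber extends the discs of $\sigma$ to disjoint embeddings of $D^n\times[0,r]$, respecting the levels between the $N_i$ and standard on the side. We use Lemma \ref{lem:cone}(b). Let the $v'$ be parallel copies of the $v$ in general position. Construct $w$ one $N_i$ at a time. It extends as an immersion because $N_i$ is $n$-connected relative to its far end, and its intersections with itself, $\sigma$ and the $v'$ can be pushed off across that end.
\end{proof}

Let $\Bord(P)$ be the classifying space of the category of all $\theta$-nullbordisms of $P$ and all $\theta$-cobordisms between them which are trivial on the boundary. Gluing on any cobordism $C$ induces an equivalence of these spaces, because the double of $C$ is cobordant to a cylinder relative to its boundary. So if $P$ bounds, then $\Bord(P)\simeq\Bord(\emptyset)\simeq\Omega^{\infty-1}MT\theta$ by \cite{GMTW}. We define
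\[E(P)=\colim_{W\in\cat R(P)^{op}}|\F(W)|.\]

\begin{proposition}\label{prop:E}
The map $|\cat R(P)|\to\Bord(P)$ is an equivalence, and the fiber of $E(P)\to\Bord(P)$ over $W$ is $GW(W)$.
\end{proposition}
\begin{proof}
The first map is bijective on $\pi_0$ by surgery below the middle dimension. Let $F(W,W')$ be the space of full morphisms, stabilized by connected sum with $S^m\times S^m$. By \cite[Thm.~1.5]{GRW17}, if a non-empty closed $\theta$-manifold of dimension $2m-1$ has a nullbordism which is $m$-connected to $B$, then the stabilized space of all such nullbordisms maps acyclically to the corresponding path space in the cobordism category. So $F(W,W')$ is homology equivalent to the space of paths from $W$ to $W'$ in $\Bord(P)$. In particular the presheaf $F(-,W')$ sends morphisms to homology equivalences. Its colimit is contractible by Lemma \ref{lem:sieve}. By \cite{MS}, $F(W',W')\to\Omega|\cat R(P)|$ is a homology equivalence. Hence the loop map $\Omega|\cat R(P)|\to\Omega\Bord(P)$ is one, so it is an equivalence.

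By Lemma \ref{lem:sieve} we may replace $\F$ by $\F^+$ in the definition of $E(P)$. The cobordisms $(W\times[0,1])\#(S^m\times S^m)$ form a natural endomorphism of the identity of $\cat R(P)$, and they act on forms by adding $\h$. So $\h$ acts invertibly on the colimit, which is therefore $\colim GW$. Now use Proposition \ref{prop:surgery}.
\end{proof}

Sending $W$ to the form on the zero module defines a map $\rho\colon\M(P)\to E(P)$, natural for admissible cobordisms. Give $U=\partial(S^m\times D^m)$ the $\theta$-structure induced from $\R^{2m}$. The moduli spaces of the manifolds $gU$ with a disc removed form an $E_{2n+1}$-algebra. It acts on all our spaces through the base disc, and its generator $t$ acts by connected sum with $U$. The notation $L\M(P)$ refers to this action.

\begin{lemma}\label{lem:pi0}
The generator $t$ acts on $E(P)$ by a map homotopic to the identity, so $\rho$ extends to $L\M(P)$. The map $\rho$ is onto on $\pi_0$. If $W_1$ and $W_2$ map to the same component, then $W_1\#gU\cong W_2\#hU$ for some $g,h$.
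\end{lemma}
\begin{proof}
The morphism $(W\times[0,1])\natural(S^m\times D^m)$ from $W$ to $W\#U$ is natural in $W$. It pulls the image of a form $x$ back to $x\perp0_1$, which surjects naturally onto $x$. This proves the first claim. For $N\colon W\to W'$ the point $(W,x(N))$ is joined to $\rho(W')$, so $\rho$ is onto on $\pi_0$.

For the last claim we show that the class of $W'$ modulo connected sum with $U$ depends only on the component of $(W,x(N))$, for full $N$. Precomposition does not change $W'$. Two forms related by a surjection become isomorphic after adding zero forms, and this adds copies of $U$ to $W'$. So suppose that $x(N)\cong x(N')$. The isomorphism is realized by a map $j$ with $q(j)=0$. Up to $h$-cobordism $N$ is a trace, and by the Whitney trick $j$ is homotopic to an embedding of this trace, whose complement is an $h$-cobordism. So the outgoing ends are $h$-cobordant.

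Finally, $h$-cobordant manifolds are stably diffeomorphic, as in \cite{HL}. Indeed, apply the preceding argument to an automorphism of $0_g$ over $K(W')$. It gives an $h$-cobordism from $W'\#gU$ to itself whose torsion is that of the automorphism. Every torsion occurs for large $g$, and the $s$-cobordism theorem completes the proof.
\end{proof}

\section{Moduli spaces of odd-dimensional manifolds}
Let $s\colon P\to P\#(S^n\times S^n)$ be the cobordism which takes $W$ to $W\natural(S^n\times D^{n+1})$, with the standard $\theta$-structure.

\begin{proposition}\label{prop:trivial}
The cobordism $s$ identifies $L\M(P)$ with a union of components of $L\M(P\#(S^n\times S^n))$.
\end{proposition}
\begin{proof}
Intersection numbers give a pairing $\lambda\colon H_1K(W)\times H_0K(W)\to R$, and self-intersection numbers in $W\times[0,1]$ give an additive map $\mu$ on $H_1K(W)$. They are restrictions of the data in Lemma \ref{lem:T}. A \emph{system of type $(k,l)$} in $W$ is an embedding of
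\[(P\times[0,1])\ \natural\ k(S^n\times D^{n+1})\ \natural\ l(S^{n+1}\times D^n)\]
extending the collar. Pairing with its spheres gives maps $\ker\mu\to R^k$ and $H_0K(W)\to R^l$, and we call the system \emph{generic} if both are onto. Let $Y_{k,l}$ be the moduli space of manifolds in $\M(P)$ with a generic system.

We will show that $LY_{k,l}\to L\M(P)$ is an equivalence. This suffices: passing to complements makes $LY_{1,0}$ a union of components of $L\M(P\#(S^n\times S^n))$, and $s$ is the map which sends $W$ to $W\#U$ with its standard $n$-sphere, so its composite with the forgetful map is $t$.

\emph{The resolution.} Single out one summand $S^a\times D^b$ of the system, where $\{a,b\}=\{n,n+1\}$, and let $I$ be the discrete set of points of a small disc in $S^a$. A \emph{dual} is a framed $b$-disc in the complement of the system which bounds the meridian $\{i\}\times S^{b-1}$ for some $i\in I$, with $\theta$-structure modelled on that in $U$. A $p$-simplex is a tuple of $p+1$ disjoint duals such that the genericity condition still holds when the resulting $b$-spheres are added to the spheres of the system.

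The union of $S^a\times D^b$ with $p+1$ thickened duals is $U\#\big(\natural_pS^b\times D^a\big)$. Removing the interior summand $U$ does not change the complement. So the $p$-th term of the resolution is a disjoint union of copies of $Y_{k-1,l+p}$ if $a=n$, and of $Y_{k+p,l-1}$ if $a=n+1$, indexed by words in $I$. The identification lies over the self-map $t$ of $\M(P)$. Once we know that this is a resolution after applying $L$, we finish by Lemma \ref{lem:induction}, applied to the fibers over $L\M(P)$ with rank $k+l$.

\emph{Contractibility.} By Lemma \ref{lem:stable} we may work in $W\#\infty U$, which we still call $W$, and we verify \ref{lem:cone}(b). Let $v'$ be a parallel copy of $v$, tubed to the standard $b$-sphere of a summand $U$ not used so far, and put the $v'$ in general position. The tuples $(\sigma,v_0,\dots,v_i,v_i',\dots,v_q')$ are simplices, and the system, $\sigma$ and all the $v'$ jointly satisfy the genericity condition. Let $Z$ be their union and $W^\circ$ its complement. The $v'$ meet at most in disjoint double circles, which do not affect cohomology in degrees $\geq3$. By duality, $H_n(W,W^\circ)=H^{n+1}(Z,P)$ is free on the meridian discs of the $(n+1)$-spheres in $Z$, and $H_{n+1}(W,W^\circ)=H^n(Z,P)$ is free on those of the $n$-spheres. The lower groups vanish, and $\pi_1W^\circ=\pi_1W$. By genericity $H_0K(W)\to H_n(W,W^\circ)$ is onto, so $W^\circ\to B$ is $n$-connected.

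Let $c$ be the meridian at a new letter, pushed slightly into $W^\circ$. We claim that it is isotopic in $W^\circ$ to the standard framed unknot, with its standard $\theta$-structure. If $b=n$ this follows from the connectivity of $W^\circ\to B$ and general position. If $b=n+1$, genericity gives $y\in H_{n+2}(B,W)$ with $\mu(y)=0$ whose image in $H_{n+1}(W,W^\circ)$ is the meridian disc. So $c$ is null-homotopic in the fiber of $W^\circ\to B$. The Hurewicz map $\pi_{n+2}(B,W^\circ)\to H_{n+2}(B,W^\circ)$ is onto, as it is for any $n$-connected pair of simply connected spaces. Hence we may choose the null-homotopy so that together with the meridian disc it represents $y$. It gives a regular homotopy from $c$ to the unknot whose trace has self-intersection $\pm\mu(y)=0$. The Whitney trick turns the trace into a concordance, and the claim follows.

Surgery on $c$ therefore turns $W^\circ$ into $W^\circ\#U$, and we identify the new summand with an unused one. After the surgery the meridian bounds a framed disc $w$, parallel to the core of the surgery. It is disjoint from $\sigma$ and the $v'$. The belt sphere meets $w$ once and misses $Z$, so adding $w$ preserves genericity.
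\end{proof}

\begin{definition}
An admissible cobordism $P\to P'$ is \emph{tame} at a component of $E(P)$ if it induces an equivalence on the fibers of $\rho\colon L\M\to E$ there. It is tame at $W$ if it is tame at $\rho(W)$, and it is \emph{tame} if it is tame everywhere.
\end{definition}

Tameness at compatible points has the two-out-of-three property, and $t$ is tame.

\begin{lemma}\label{lem:s}
The cobordism $s$ is tame.
\end{lemma}
\begin{proof}
Let $W_1$ be the complement in $W$ of a trivial neat $n$-disc near the base disc, so that $K(W_1)=K(W)\oplus R$. Surgery on the meridian is a morphism $W_1\to sW$ which is natural in $W$. It pulls the image of a form $x$ over $K(W)$ back to $(x\perp0_1,\text{last coordinate})$. By Lemma \ref{lem:mono} and Proposition \ref{prop:E}, $s$ induces an inclusion of components on $E$. It does so on $L\M$ by Proposition \ref{prop:trivial}. By Lemma \ref{lem:pi0} the image in $L\M$ is the preimage of the image in $E$.
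\end{proof}

Call a cobordism $P'\to P$ \emph{high} if it is built from its \emph{outgoing} end $P$ by attaching handles of index between $1$ and $n$, away from the base disc. It is then $n$-connected relative to $P'$. The fiber of $\M(P')\to\M(P)$ over $W$ is the space of embeddings of these handles in $W$. It is non-empty because $W\to B$ is $n$-connected.

Let $I$ be an infinite set, and suppose that for each $i\in I$ we are given a finite family of such handles, all with disjoint attaching spheres in $P$. Each word $\sigma$ of distinct letters gives a high cobordism $P_\sigma\to P$.

\begin{lemma}\label{lem:descent}
The semi-simplicial spaces $\coprod_\sigma L\M(P_\sigma)$ and $\coprod_\sigma E(P_\sigma)$ realize to $L\M(P)$ and $E(P)$. If all face maps are tame, then so is each $P_i\to P$.
\end{lemma}
\begin{proof}
For $\M$ apply Lemma \ref{lem:cone}(a) to the fiber over $W$. Cores of dimension at most $n$ are disjoint in general position.

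For $E$ take the fiber over $W\in\Bord(P)$. Embed all the handles in $W$ with disjoint cores, and call the complements $W_\sigma$. (For uncountable $I$, do this for countable subsets and take a filtered colimit.) By Proposition \ref{prop:E} we must show that the spaces $GW(W_\sigma)$ resolve $GW(W)$. The complex $K(W_\sigma)$ is the fiber product of the $K(W_i)$ over $K(W)$. So the fiber of the right fibration $\F^+(W_\sigma)\to\F^+(W)$ over $x$ is the space of jointly full tuples of lifts of $x$ to the $K(W_i)$. We use Lemmas \ref{lem:stable} and \ref{lem:cone}(a). For a new letter $i$ take any lift of $x$, and extend it over unused hyperbolic planes so as to hit generators of $H_0\fib(K(W_i)\to K(W))$. This is the required vertex $w$.

The last statement follows from Lemma \ref{lem:puppe}.
\end{proof}

Call $P$ \emph{ample} if it is connected and $\pi_1P\to\pi_1B$ is onto. If $P'\to P$ is high and $P$ is ample, then $P'$ is ample. A \emph{marking} of $W$ is a finite family of disjoint neat framed $n$-discs whose boundaries and $\theta$-structures are those of trivial discs in the collar. Its complement $W_1$ maps to $W$ under a high cobordism, and we call the marking tame if this cobordism is tame at $W_1$. Each disc has a class in $H_0K(W)$, which measures its difference from the trivial disc.

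\begin{lemma}\label{lem:marking}
If $P$ is ample, then all markings are tame.
\end{lemma}
\begin{proof}
Say that $W$ is \emph{saturated} if $\ker(\pi_nW\to\pi_nB)$ lies in the image of $\pi_nP$. We begin with three observations.
\begin{enumerate}[(i)]
\item If the classes of a marking generate $H_0K(W)$, then the complement is saturated. Indeed, its $H_0K$ is generated by longitudes and meridians, and its boundary is ample.
\item If $W$ is saturated, then every marking is tame. The discs are trivial in $\pi_n(W,P)$, so they are regularly homotopic to trivial discs if the boundaries are allowed to move. Pushing the intersections of the traces off across $P\times[0,1]$ gives a concordance, hence an isotopy. So the complement is $s^rW$, and our cobordism is a left inverse of $s^r$. Apply Lemma \ref{lem:s}.
\item The standard marking of $W\#gU$, given by the $n$-spheres of $gU$, is tame. Its complement is $s^gW$, and the composite with $s^g$ is $t^g$.
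\end{enumerate}
Call a component of $E$ \emph{good} if it contains the image of a saturated manifold. By Lemma \ref{lem:pi0}, a manifold in a good component is, after stabilization, the connected sum of a saturated manifold with copies of $U$. By (iii) it then has a tame marking with saturated complement.

Suppose that $a$ is a marking of $W$ such that $W$ and $W\setminus a$ both lie in good components. After stabilization, choose tame markings $b$ of $W$ and $c$ of $W\setminus a$ with saturated complements. By general position $b$ misses $a$ and $c$. By (ii), the marking $a\cup b\cup c$ of $W$ and the marking $b\cup c$ of $W\setminus a$ are tame. Hence $a$ is tame.

Now let $I$ contain infinitely many letters for markings of each size. In the resolutions of Lemma \ref{lem:descent} keep only those components which are good and all of whose faces, for non-empty subwords, are good. We claim that these are still resolutions. It suffices to choose the vertex $w$ so that its classes generate $H_0K$ of the marked manifold, since by (i) every tuple containing $w$ is then good. For $\M$ this is clearly possible.

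For $E$ let $W_\sigma$ be the complement of trivial discs in $W$. A lift of $x=(A,f,\tau)$ is then a tuple of functionals on $A$, one for each disc. Realize a lifted form by a trace on $W_\sigma$ and fill the discs back in. This gives a realization $N\colon W\to W'$ of $x$ and a marking of $W'$. As $N$ is full, $H_0K(W')$ is the cokernel of $D(x)\to H_m(N,W')=A^*$. A marked disc is trivial in $W$ and links the attaching spheres as its functional prescribes, so up to sign its class is the class of that functional. For $w$ we take generators of $A^*$, each increased by a coordinate functional of its own unused hyperbolic plane. The added terms vanish in the cokernel, and they ensure fullness. This proves the claim.

We have shown that the face maps of the restricted resolutions are tame. By Lemma \ref{lem:puppe}, every marking with saturated complement is tame. Any marking $a$ extends to such a marking $a\cup b$ by (i). Then $a\cup b$ is tame, and so is the marking $b$ of $W\setminus a$. Hence $a$ is tame.
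\end{proof}

\begin{proposition}\label{prop:tame}
Every high cobordism to an ample manifold is tame. For any $P$ there is a tame high cobordism $P'\to P$ such that $P'\to B$ is $n$-connected.
\end{proposition}
\begin{proof}
For the first statement it suffices to treat a single handle, of index $j$ relative to $P$. We use descending induction on $j$. Apply Lemma \ref{lem:descent} to parallel copies of the handle. Each face map is given by a $j$-handle parallel to one already attached, so its attaching sphere and $\theta$-structure are trivial. If $j=n$ it is tame by Lemma \ref{lem:marking}. If $j<n$, the complement of the trivial $j$-disc in a collar is a section of the face map. It is a high cobordism with one handle of index $j+1$, so it is tame by induction. The section is onto on $\pi_0\M$, because embeddings of a $j$-handle are unique up to isotopy when $j<n$. So the face map is tame.

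For general $P$, choose a family of $1$-handles which makes the boundary ample, and apply Lemma \ref{lem:descent} to its parallel copies. The face maps are tame by the first statement, so this cobordism is tame. Then attach further handles of index at most $n$ until the cobordism, and hence its incoming end, is $n$-connected to $B$.
\end{proof}

Let $\Path(P)$ be the space of paths from $\emptyset$ to $P$ in the classifying space of the $(2n+1)$-dimensional cobordism category. If it is non-empty it is equivalent to $\Omega^\infty MT\theta'$, and $\M(P)\to\Path(P)$ is the Pontryagin--Thom map \cite{GMTW}. Since $\Bord$ is a local system on this category, transporting $\emptyset\in\Bord(\emptyset)$ along a path defines a map $\Path(P)\to\Bord(P)$. Its restriction to $\M(P)$ is the inclusion of objects.

\begin{theorem}\label{thm:main}
The square
\[\xymatrix{L\M(P)\ar[r]\ar[d]_\rho&\Path(P)\ar[d]\\E(P)\ar[r]&\Bord(P)}\]
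is homotopy cartesian. The fiber of the top map over the image of $W$ is $GW(W)$.
\end{theorem}
\begin{proof}
The square is natural for admissible cobordisms, which act by equivalences on the right-hand column. High cobordisms are onto on $\pi_0E$. So by Proposition \ref{prop:tame} we may assume that the given boundary is $n$-connected to $B$. Let $J$ be the union of its handles of index at most $n$ in some decomposition, with the base disc in its interior.

Let $\cat C$ be the cobordism category whose objects are the closed $\theta$-manifolds $P\supseteq J$ which are $n$-connected to $B$, and whose morphisms are the cobordisms which contain $J\times[0,1]$ and are $n$-connected to $B$. In the notation of \cite{GRW14} this is $\mathcal C^{\kappa,l}_{\theta',J}$ with $\kappa=l=n-1$. By \cite[Cor.~2.17, Thms.~3.1 and 4.1]{GRW14}, its inclusion in the whole cobordism category is an equivalence on classifying spaces. For $d=2n+1$ the hypotheses are that $2\kappa\leq d-2$, $2(l+1)<d$, $l\leq\min(\kappa,d-\kappa-2)$, that $J$ has handles of index less than $d-\kappa-1$, and that $J\to B'$ is $(l+1)$-connected. All of them hold. In particular $\colim_{\cat C}\Path\simeq\ast$.

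Write $P_k=P\#k(S^n\times S^n)$, with the sum formed inside $J$. Gluing in $J\times[0,1]$ identifies $\M(P_k)$ with the space of morphisms from $J\cup(\bar J\#k(S^n\times S^n))$ to $P$. The connectivity conditions agree, because $J\to B$ is $n$-connected and the kernel of $\pi_{n-1}\partial J\to\pi_{n-1}J$ already dies in $P_k$. So $P\mapsto\M(P_k)$ is corepresentable, and
\[\colim_{P\in\cat C}L\M(P_k)\simeq\ast.\]

Every morphism $C\colon P\to P'$ of $\cat C$ gives a tame cobordism $P_k\to P'_k$. To see this, choose spheres which are trivial in $B$ and generate $\pi_n(C,P)$. They factor $C$ as some $s^r$ followed by a cobordism which is $n$-connected relative to its incoming end. The latter is high by \cite{Wall71}, as $n\geq3$. Now apply Lemma \ref{lem:s} and Proposition \ref{prop:tame}.

Put $\Phi_k=\colim_{P\in\cat C}E(P_k)$. It is connected because $\rho$ is onto on $\pi_0$. Lemma \ref{lem:puppe} gives fiber sequences
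\begin{equation}\label{eq:fibers}
L\M(P_k)\to E(P_k)\to\Phi_k,\qquad\Path(P)\to\Bord(P)\to\colim_{\cat C}\Bord .
\end{equation}
For $k=0$ the first maps to the second. So the theorem will follow if
\begin{equation}\label{eq:goal}
\Phi_0\longrightarrow\colim_{\cat C}\Bord
\end{equation}
is an equivalence. Note that $\Omega\Phi_k$ is the fiber of $\rho$. By Lemma \ref{lem:marking}, filling in a marked disc therefore gives an equivalence $\Phi_{k+1}\to\Phi_k$.

For $V\in\cat Q$ let $\F(W;V)$ be the category of forms $(A,f,\tau)$ over $K(W)$ with a surjection $u\colon A\to V$. A morphism $(p,q)$ of $\cat Q$ acts by
\[(A,f,\tau,u)\mapsto(A,f,\tau+u^*q,pu).\]
This commutes with both functorialities in $W$, so we obtain a functor on $\cat Q$,
\[\Psi(V)=\colim_{P\in\cat C}\ \colim_{W\in\cat R(P)^{op}}|\F(W;V)|.\]
Removing $k$ trivial $n$-discs from $W$ gives a manifold with boundary $P_k$ and kernel $K(W)\oplus R^k$, and hence a map $\Psi(R^k)\to\Phi_k$. It is an equivalence already for each $P$. Indeed, full morphisms of $\cat R(P)$ carry $\F(-;R^k)$ into $\F^+(K(-)\oplus R^k)$. So by the proof of Proposition \ref{prop:E} both sides fiber over $\Bord(P)\simeq\Bord(P_k)$ with fiber $GW(K(W)\oplus R^k)$.

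It follows that $\Psi$ inverts the standard projections $R^{k+1}\to R^k$. Any morphism of $\cat Q$ becomes isomorphic to a composite of these after precomposition with such a composite, because its kernel is stably free. So $\Psi$ inverts all morphisms, and $\Phi_0=\Psi(0)\simeq\colim_{\cat Q}\Psi$ by Lemma \ref{lem:Q}.

We now take the colimit over $\cat Q$ first. For a fixed pair $(A,f)$, the functor which sends $V$ to the set of all $(\tau,u)$ is corepresented by $A$, since $T(A,f)$ is a $Q(A)$-torsor. Its colimit is a point, so
\[\colim_{V\in\cat Q}|\F(W;V)|\simeq|\cat S(K(W))|.\]
By Lemmas \ref{lem:sieve} and \ref{lem:sur}, the colimit of these spaces over $W$ is $|\cat R(P)|\simeq\Bord(P)$. Thus \eqref{eq:goal} is an equivalence. The statement about the fiber follows from Proposition \ref{prop:E}.
\end{proof}

\begin{remark}\label{rem:general}
Let $W$ be any compact connected $(2n+1)$-manifold with boundary $P\neq\emptyset$, and let $B$ be the $n$-th Moore--Postnikov stage of $W\to BO(2m)$. If $(W,P)$ is $(n-1)$-connected, then the component of $W$ in $\M(P)$ is $B\Diff_\partial(W)$. In general one recovers $B\Diff_\partial(W)$ by dividing out the homotopy automorphisms of $B$ over $BO(2m)$ and under $P$, as in \cite{GRW17}.

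If $\pi_1W$ is infinite, this $B$ need not have finite $m$-skeleton. It is always a filtered colimit of finite complexes $B_\alpha$ obtained from $W$ by attaching cells of dimension at least $m$. The square is natural in $B_\alpha$, and $L\M$, $\Path$ and $\Bord$ commute with this colimit. So the square remains cartesian if $E(P)$ and $GW(W)$ are defined as the colimits over $\alpha$.
\end{remark}

\begin{example}\label{ex:classical}
Suppose that $W\to B$ is $(n+1)$-connected, so that $H_0K(W)=0$. The values of $\mu$ on $H_1K(W)$ define a form parameter $\Lambda$ in the sense of Bak. By \eqref{eq:aut}, the automorphism group of $\h^g$ as a reduced form is the unitary group $U_{2g}^{\varepsilon}(R,\Lambda)$. So the component of the fiber which contains $W$ is $BU^{\varepsilon}_\infty(\Z[\pi_1W],\Lambda)^+$.
\end{example}

\begin{proposition}\label{prop:handles}
If an admissible cobordism $P\to P'$ is built from $P$ with handles of index at least $n+2$, then $L\M(P)\to L\M(P')$ is an equivalence.
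\end{proposition}
\begin{proof}
The maps of kernels have $1$-connective fibers. Apply Lemma \ref{lem:trunc} and Theorem \ref{thm:main}.
\end{proof}

The bound is sharp. Two-component links of $n$-spheres in a disc with different linking numbers have complements $W$ with different kernels of $H_n(\partial W)\to H_n(W)$. So handles of index $n+1$ need not act injectively on $\pi_0$. In dimension $2m$, by contrast, all handles of index at least $m$ induce isomorphisms on stable homology \cite{GRW17}.

Now let $B$ be simply connected and of finite type. The rational cohomology of $\Omega_0^\infty MT\theta'$ is the free graded commutative algebra on classes $\kappa_c$ of degree $|c|-2n-1$, where $c$ runs through a basis of $H^{>2n+1}(B';\Q)$. Let $\mathcal L_i\in H^{4i}(B';\Q)$ be the Hirzebruch classes.

\begin{proposition}\label{prop:rational}
Assume that $\mathcal L_i\neq0$ whenever $4i>2n+2$. Then the rational cohomology of each component $X$ of $L\M(P)$ is the quotient of $H^*(\Omega_0^\infty MT\theta';\Q)$ by the ideal generated by these $\kappa_{\mathcal L_i}$ and by the classes of degree one which vanish on $X$.
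\end{proposition}
\begin{proof}
Let $Y$ be the covering of $\Omega_0^\infty MT\theta'$ given by the image of $\pi_1X$. Its cohomology is the quotient by the stated classes of degree one. The fiber $G$ of $X\to Y$ is a component of $GW(W)$. By Lemma \ref{lem:borel}, $H^*(G;\Q)$ is polynomial on one generator in each degree $4i-2m>0$.

The classes $\kappa_{\mathcal L_i}$ vanish on $X$ by \cite{Ebert}. So $X\to Y$ lifts to the fiber $Y'$ of the map $Y\to\prod_iK(\Q,4i-2m+1)$ which they define. On fibers over $Y$ we get classes $u_i\in H^{4i-2m}(G;\Q)$. By assumption $\kappa_{\mathcal L_i}$ is non-zero on some sphere in $Y$, and $u_i$ is then non-zero on the boundary of this sphere in $\pi_*G$. So each $u_i$ is indecomposable, and the map of fibers is a rational homology equivalence. Hence so is $X\to Y'$, and $Y'$ has the stated cohomology.
\end{proof}

\begin{example}\label{ex:HP}
Let $B$ be the $n$-connected cover of $BO(2m)$ and $P=S^{2n}$. The hypothesis holds because all coefficients of the Hirzebruch polynomials are non-zero \cite{BB}. Here $\M(P)$ is the monoid of all $(n-1)$-connected $n$-parallelizable manifolds studied in \cite{HP}, with arbitrary linking forms. By Proposition \ref{prop:rational}, the rational homology of each component of $L\M(P)$ injects into that of $\Omega_0^\infty MT\theta'$. Passing to a colimit, the same holds for the unit component of the group completion. So all its rational cohomology comes from $MT\theta'$. For the manifolds $gU$ the proposition agrees with the computation of \cite{ER} in degrees up to $n-3$.
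\end{example}

\appendix
\section{Appendix: Rational cohomology of $GW(K)$}

\begin{lemma}\label{lem:borel}
Let $R=\Z$. The rational cohomology of each component of $GW(K)$ is a polynomial algebra on generators of degrees $4,8,12,\dots$ if $\varepsilon=1$, and $2,6,10,\dots$ if $\varepsilon=-1$.
\end{lemma}
\begin{proof}
We use Proposition \ref{prop:reduced}. Let $A$ and $D$ be the rationalizations of the two modules attached to $\bar x\perp\h^g$. Since the form is reduced, $\lambda$ embeds $D$ in $A^*$. Write $D=D_0\oplus V$, where $D_0$ is the radical of the bilinear form $\lambda(-,\partial-)$. The space $D_0$ does not depend on $g$, and $V$ is nonsingular of Witt index at least $g$.

The equations \eqref{eq:aut} define an algebraic group over $\Q$, and up to a finite kernel $\Aut(\bar x\perp\h^g)$ is an arithmetic subgroup of it. Its Lie algebra consists of the $(-\varepsilon)$-symmetric tensors in $A^*\otimes A^*$ which lie in $D\otimes A^*$. These are the $(-\varepsilon)$-symmetric tensors in $D\otimes D$. So the group is an extension of the isometry group $O(V)$ by a unipotent group with Lie algebra
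\[\mathfrak u=(V\otimes D_0)\oplus Z,\]
where $Z$ is the space of $(-\varepsilon)$-symmetric tensors in $D_0\otimes D_0$ and the bracket contracts the two factors $V$.

By Nomizu's theorem \cite{Nomizu}, the unipotent part of the arithmetic group has cohomology $H^*(\mathfrak u)$. By Borel's theorems \cite{Borel74,Borel81}, in each fixed degree and for large $g$, the cohomology of an arithmetic subgroup of $O(V)$ with coefficients in $H^q(\mathfrak u)$ is the tensor product of the stated polynomial algebra with $H^q(\mathfrak u)^{O(V)}$, compatibly with stabilization. By the first and second fundamental theorems of invariant theory, the invariant part of the Chevalley--Eilenberg complex of $\mathfrak u$ is, in a range growing with $g$, the Koszul complex $\Lambda(Z^*)\otimes\mathrm{Sym}(Z^*)$. Its cohomology is $\Q$ in degree $0$.
\end{proof}

\end{document}
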